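\documentclass[final,leqno]{siamltex}
\usepackage{amsmath,amsfonts,amssymb}
\newtheorem{remark}{Remark}[section]
\def\vphi{\varphi}
\def\vep{\varepsilon}
\def\nab{\nabla}
\def\Ome{\Omega}
\def\bu{\mathbf{u}}
\def\bv{\mathbf{v}}
\def\Ec{\mathcal{E}}
\def\Cc{\mathcal{C}}
\def\Jc{\mathcal{J}}
\def\Lc{\mathcal{L}}
\def\Xc{\mathcal{X}}
\def\Psf{\mathsf{P}}
\def\PP{\mathbb{P}}
\def\EE{\mathbb{E}}
\def\oG{\overline{G}}
\newcommand{\Lt}[1]{\|#1\|_{L^2}}

\begin{document}

\title{The Continuum Limit of a Fluctuating Darcy--Cahn--Hilliard Model for the Hele-Shaw Flow and its Logarithmically Enhanced Mobility}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the continuum limit of the two-dimensional Darcy--Cahn--Hilliard system with thermal noise in both the Darcy law and the diffusive flux. The system is a scaling critical quasilinear stochastic PDE, and its equilibrium is the non-Gaussian $P(\vphi)_2$ measure. We consider its Fourier--Galerkin approximation with cutoff $N$, mobility $\lambda$ and Darcy coefficient $\gamma$, started from a bounded density with respect to equilibrium. It is proved that, once time is rescaled by $\kappa_N=\lambda+\gamma\log N/(4\pi)$, the solution converges in law to the stochastic Cahn--Hilliard equation without flow. No smallness of the coupling or of the potential is needed, and $\lambda/\gamma$ may tend to zero at any rate slower than every power of $N$. Hence the hydrodynamic coupling disappears in the limit and is converted into diffusion. For a massless Gaussian free energy we obtain the relaxation rate $\frac{\gamma}{4\pi}|k|^4\log\frac1{|k|}$ for long waves. The main step is a sharp lower bound for the dissipation, valid for each fixed configuration of the long waves. It is proved by constructing a dual flux that moves every error to strictly smaller scales.
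\end{abstract}

\begin{keywords}
Hele-Shaw flow, Darcy law, stochastic Cahn--Hilliard equation, critical singular SPDE, mode coupling, Dirichlet form, Mosco convergence.
\end{keywords}

\begin{AMS}
60H17, 60J46, 35R60, 76D27, 82C27
\end{AMS}

\section{Introduction}\label{sec-1}
A Hele-Shaw cell confines a fluid to the narrow gap between two parallel plates. Friction at the plates dominates the other viscous forces, so the gap-averaged velocity obeys Darcy's law. If the cell contains a binary mixture, the composition is carried by the flow, diffuses along gradients of the chemical potential, and exerts a capillary force on the fluid. This leads to the Darcy--Cahn--Hilliard (DCH) system \cite{llg}. At positive temperature, each of the two dissipative mechanisms is accompanied by a random force whose strength is fixed by the fluctuation--dissipation relation.

With the temperature normalized to one, the fluctuating DCH system on the torus $\Ome=(\mathbb{R}/2\pi\mathbb{Z})^2$ reads
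\begin{align}
\bu&=-\nab p-\gamma\vphi\nab\mu+\sqrt{2\gamma}\,\zeta_1,\qquad \operatorname{div}\bu=0, \label{eq1.1}\\
\vphi_t+\bu\cdot\nab\vphi-\lambda\Delta\mu&=\sqrt{2\lambda}\,\operatorname{div}\zeta_2, \label{eq1.2}\\
\mu&=-\Delta\vphi+W'(\vphi). \label{eq1.3}
\end{align}
Here $\vphi$ is the phase field, which has mean zero, $\mu$ is the chemical potential, $\bu$ is the velocity and $p$ is the periodic pressure. The fields $\zeta_1,\zeta_2$ are independent vector-valued space-time white noises. The mobility $\lambda$ is positive and the Darcy coefficient $\gamma$ is nonnegative. The potential $W$ is zero or a polynomial of even degree with positive leading coefficient, for instance the double well $\frac14(\vphi^2-1)^2$. The system is the Hele-Shaw counterpart of model H of Hohenberg and Halperin \cite{hh}.

Let $\PP$ be the $L^2$ projection onto divergence-free fields. Without noise, the free energy $\Jc(\vphi)=\int_\Ome[\frac12|\nab\vphi|^2+W(\vphi)]\,dx$ satisfies the energy law
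\begin{equation}\label{eq1.4}
\frac{d}{dt}\Jc(\vphi)+\lambda\Lt{\nab\mu}^2+\gamma\Lt{\PP(\vphi\nab\mu)}^2=0 .
\end{equation}
Thus, once the pressure is eliminated, the dissipation is a quadratic form in $\mu$ that depends on $\vphi$; a discrete version of this form appears in \cite[Lemma 3.1]{fw}. With noise, the same form defines a diffusion that is formally reversible for $e^{-\Jc}d\vphi$.

In equilibrium $\vphi$ is only a distribution, so \eqref{eq1.1}--\eqref{eq1.3} must be regularized. For $\gamma=0$ it suffices to Wick order the potential, and the resulting equation was solved by R\"ockner, Yang and Zhu \cite{ryz} for quartic $W$. For $\gamma>0$ the situation changes. The energy $\Lt{\nab\vphi}^2$ is dilation invariant in the plane, and the two dissipative terms in \eqref{eq1.4} scale in the same way. The system is therefore quasilinear and scaling critical. It lies outside the subcritical range in which fourth order equations with thermal noise are treated by regularity structures \cite{gt}. Dirichlet form methods for the related thin-film equation are developed in \cite{gos}. To our knowledge, the continuum limit of \eqref{eq1.1}--\eqref{eq1.3} has not been identified for any $\gamma>0$.

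Mode coupling theory predicts that thermal flows enhance diffusion \cite{kawasaki,hh}; see \cite{dfv} for a passively advected concentration. Rigorous limits of this type are known for transport noise that does not react to the transported field \cite{fl,galeati}. Here the velocity does react, through the force $\vphi\nab\mu$, and this could reduce the enhancement. For critical equations at fixed coupling, logarithmic superdiffusion has been established by variational estimates in Fock space \cite{lqsy,yau,cet}. Full scaling limits were obtained by Cannizzaro, Moulard and Toninelli \cite{cmt} for the planar stochastic Burgers equation, and by Cannizzaro, Klose and Moulard \cite{ckm} for more general nonlinearities. These are central limit theorems, with a linear limit equation. In the present problem the equilibrium is non-Gaussian and the limit is nonlinear.

We truncate the system to frequencies $|k|\le N$ and allow $\lambda=\lambda_N$ and $\gamma=\gamma_N$ to depend on $N$, subject only to
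\begin{equation}\label{hyp}
\log\Bigl(1+\frac{\gamma_N}{\lambda_N}\Bigr)=o(\log N).
\end{equation}
This includes all fixed $\lambda>0$ and $\gamma\ge0$. Our main result, Theorem \ref{thm4.1}, says that the solution behaves like the stochastic Cahn--Hilliard equation with no flow and with mobility
\begin{equation}\label{kappa}
\kappa_N:=\lambda_N+\frac{\gamma_N}{4\pi}\log N .
\end{equation}
The constant in \eqref{kappa} comes from averaging the dissipation over the short waves, which easily gives an upper bound. The difficulty is the lower bound, since $\lambda_N$, the only source of ellipticity, is negligible compared with $\kappa_N$. We prove it with Thomson's principle in Fock space, as in the variational approach cited above. The correctors are built one scale at a time, an idea used for diffusion in random drifts in \cite{cmow,abk}. Two features of our construction are important. Each correction lives at frequencies well above those of the error it removes, which gives estimates uniform in the chaos degree. Moreover, the long waves are kept frozen, which allows us to pass from the Gaussian measure to the interacting one.

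Three sections follow. Section~\ref{sec-2} defines the truncated system and the limit equation through their Dirichlet forms and collects some estimates for the Gibbs measures. In Section~\ref{sec-3} we eliminate the short waves and prove the sharp lower bound for the dissipation. Section~\ref{sec-4} deduces convergence of the forms in the sense of Mosco \cite{mosco}, for bounded sequences, and then convergence of the processes. It ends with the consequences for fixed coefficients, for weak coupling and for long Gaussian waves.

\section{Analysis of the stochastic model}\label{sec-2}
We write $e_k=(2\pi)^{-1}e^{ik\cdot x}$ for $k\in\mathbb{Z}^2$. For $N\ge2$, $V_N$ is the space of real trigonometric polynomials with frequencies $0<|k|\le N$, and $\Pi_N$ is the projection onto $V_N$. The $L^2(\Ome)$ gradient of a function $F$ on $V_N$ is denoted by $DF\in V_N$. We identify $F$ with $F\circ\Pi_N$. The Gaussian free field $\nu$ is the law of
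\[
\vphi=\sum_{k\ne0}|k|^{-1}\xi_ke_k ,
\]
where the $\xi_k$ are standard complex Gaussians, independent except for $\xi_{-k}=\overline{\xi_k}$. The norm of $L^r(\nu)$ is $\|\cdot\|_r$. The letters $c,C$ denote positive constants that do not depend on $N$.

Let $U_N=\int_\Ome:\!W(\Pi_N\vphi)\!:dx$, with Wick ordering relative to $\nu$, and put $d=\max\{2,\deg W\}$. We use two classical facts. First, by Nelson's estimates \cite[Ch.~V]{simon}, \cite{ot}, there is a random variable $U$ such that
\begin{equation}\label{nelson}
\|U-U_N\|_2\le CN^{-1/2},\qquad \sup_N\|e^{-U_N}\|_r<\infty\quad\forall r<\infty .
\end{equation}
Hence $w_N:=e^{-U_N}/\|e^{-U_N}\|_1$ converges to $w:=e^{-U}/\|e^{-U}\|_1>0$ in every $L^r(\nu)$, $r<\infty$. We set $\rho=w\nu$, and we let $\rho_N$ be the marginal of $w_N\nu$ on $V_N$. Second, by hypercontractivity \cite[Ch.~5--6]{janson}, every polynomial $Y$ of degree at most $d$ satisfies
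\begin{equation}\label{hyper}
\|Y\|_r\le C(r,d)\|Y\|_2,\qquad \nu\bigl(|Y|>t\|Y\|_2\bigr)\le C\exp(-ct^{2/d}).
\end{equation}

Let $\{\mathbf{z}_\alpha\}$ be a real orthonormal Fourier basis of the divergence-free fields and let $Y_\alpha(\vphi)=\Pi_N(\mathbf{z}_\alpha\cdot\nab\vphi)$. These are skew-symmetric linear maps of $V_N$, and only finitely many are nonzero. Since $\PP(\mu\nab\vphi)=-\PP(\vphi\nab\mu)$, the Galerkin approximation of \eqref{eq1.1}--\eqref{eq1.3} is the Stratonovich equation
\begin{equation}\label{galerkin}
d\vphi+\sum_\alpha Y_\alpha(\vphi)\bigl[\gamma_N(\mu,Y_\alpha(\vphi))\,dt+\sqrt{2\gamma_N}\circ d\beta_\alpha\bigr]
=\lambda_N\Delta\mu\,dt+\sqrt{2\lambda_N}\,\Pi_N\operatorname{div}dB
\end{equation}
on $V_N$. Here $\mu=-\Delta\vphi+DU_N$, the $\beta_\alpha$ are independent Brownian motions, and $B$ is an independent cylindrical Wiener process. The vector fields $Y_\alpha$ have zero divergence on $V_N$. Therefore the generator of \eqref{galerkin} is symmetric in $L^2(\rho_N)$, with Dirichlet form $\int\Gamma_N(F)\,d\rho_N$, where
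\begin{equation}\label{Gamma}
\Gamma_N(F):=\lambda_N\Lt{\nab DF}^2+\gamma_N\Lt{\PP(DF\,\nab\Pi_N\vphi)}^2 .
\end{equation}
The energy of a radial cutoff tends to zero as its radius grows, so the diffusion is conservative and $\rho_N$ is invariant.

Let $\Cc$ be the set of bounded smooth functions on some $V_n$ whose derivatives have polynomial growth.

\begin{definition}\label{def2.1}
Let $\vphi^N$ solve \eqref{galerkin}. The rescaled solution is $\Phi^N(t):=\vphi^N(t/\kappa_N)$. Its Dirichlet form $\Ec_N$, and the limit form $\Ec$, are the closures of
\[
\Ec_N(F)=\frac1{\kappa_N}\int\Gamma_N(F)\,d\rho_N,\quad F\in C_c^\infty(V_N),\qquad
\Ec(F)=\int\Lt{\nab DF}^2\,d\rho,\quad F\in\Cc,
\]
in $L^2(\rho_N)$ and $L^2(\rho)$, respectively. Both equal $+\infty$ outside their domains. Their generators are $L_N$ and $L$, and their semigroups are $P^N_t$ and $P_t$.
\end{definition}

\begin{remark}\label{rem2.1}
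The form $\Ec$ is closable because $\rho$ has a square integrable logarithmic derivative in each Fourier direction \cite{ar}. It is the Dirichlet form of the stochastic Cahn--Hilliard equation
\begin{equation}\label{sch}
\Phi_t=\Delta\bigl(-\Delta\Phi\,+:\!W'(\Phi)\!:\bigr)+\sqrt2\,\operatorname{div}\zeta .
\end{equation}
For $W=\frac14\vphi^4$, up to normalizations, the diffusion associated with $\Ec$ is identified in \cite{ryz} with the unique solution of \eqref{sch}. We do not use this identification in the proofs.
\end{remark}

The next lemma shows that rare events can be cut off at no cost. Fix a smooth function $\vartheta:\mathbb{R}\to[0,1]$ that equals $1$ on $[-\frac12,\frac12]$ and vanishes outside $(-1,1)$.

\begin{lemma}\label{lem2.1}
Let $2\le n\le N$, and let $Y$ be a real polynomial on $V_N$ of degree at most $d$ with $\|Y\|_2\le Cn^{-1/4}$. Then $\chi=\vartheta(Y)$ satisfies
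\[
\nu(\chi\ne1)+\Ec(\chi)+\Ec_N(\chi)\le CN^6\exp\bigl(-cn^{1/(2d)}\bigr).
\]
\end{lemma}

\begin{proof}
By \eqref{hyper}, $\nu(|Y|\ge\frac12)\le C\exp(-cn^{1/(2d)})$. The gradient $D\chi$ vanishes outside this event. Since $\lambda_N\le\kappa_N$, $\gamma_N\le C\kappa_N$ and $\PP(h\nab\vphi)=-\PP(\vphi\nab h)$, we have
\[
\kappa_N^{-1}\Gamma_N(\chi)+\Lt{\nab D\chi}^2\le C\bigl(1+\|\Pi_N\vphi\|_{L^\infty}^2\bigr)\Lt{\nab DY}^2\,\mathbf{1}_{\{|Y|\ge1/2\}} .
\]
The chaos expansion gives $\int\Lt{\nab DY}^2d\nu\le dN^4\|Y\|_2^2$. Also $\|\Pi_N\vphi\|_{L^\infty}\le\sum_{0<|k|\le N}|k|^{-1}|\xi_k|$, whose $L^r(\nu)$ norm is at most $C(r)N$. The claim follows from H\"older's inequality, \eqref{nelson} and \eqref{hyper}.
\end{proof}

We conclude with the ergodicity of the limit.

\begin{lemma}\label{lem2.2}
For every $g\in L^2(\rho)$, $P_tg\to\int g\,d\rho$ in $L^2(\rho)$ as $t\to\infty$.
\end{lemma}

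\begin{proof}
By the spectral theorem it suffices to show that $\Ec(F)=0$ forces $F$ to be constant. Take $F_m\in\Cc$ with $F_m\to F$ in $L^2(\rho)$ and $\Ec(F_m)\to0$, and fix a real Fourier coordinate. On almost every line in this direction, $U$ is a polynomial, so $\rho$ has a positive continuous conditional density. Along a subsequence, $F_m\to F$ and $F_m'\to0$ locally in $L^2$ on almost every such line. Thus $F$ does not depend on this coordinate. As the coordinate is arbitrary, Kolmogorov's zero--one law for $\nu$ shows that $F$ is constant.
\end{proof}

\section{Elimination of the short waves}\label{sec-3}

\subsection{Formulation in Fock space}\label{sec-3.1}
Fix $\delta\in(0,1)$, let $n=\lfloor N^{\delta/10}\rfloor$, and take $N$ so large that $64n\le N^\delta$. In this section all constants $c,C$ are absolute. We write $\Pi_N\vphi=\vphi_<+\vphi_>$, where $\vphi_<=\Pi_n\vphi$ is held fixed and $\vphi_>$ has frequencies in
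\[
S:=\{p\in\mathbb{Z}^2:\ n<|p|\le N\}.
\]
Gaussian expectation over $\vphi_>$ is denoted by $\EE_>$. We put $\langle f,f'\rangle=\EE_>[\overline ff']$ and $\|f\|^2=\langle f,f\rangle$.

For $p\in S$ let $a_p=\partial/\partial\xi_p$. Then $[a_p,a_{p'}^*]=\delta_{pp'}$ and $\xi_p=a_p^*+a_{-p}$ as operators. A \emph{configuration} is a finite multiset $s$ of points of $S$, called particles. We identify $s$ with the normalized vector $(\prod_{p\in s}a_p^*)1$. These vectors form an orthonormal basis, and $a_p^*a_p$ counts the particles at $p$. Let $K=\sum_p|p|^4a_p^*a_p$.

Let $G\in C_c^\infty(V_N)$, $h=DG$, and $\hat h_k=\int_\Ome he_k\,dx$. Write $h=h_<+h_>$ with $h_<=\Pi_nh$. For $p\in S$ we have $\hat h_p=|p|a_pG$. Hence
\begin{equation}\label{dualK}
|\langle f,G\rangle|\le\|K^{-1/2}f\|\,\bigl(\EE_>\Lt{\nab h}^2\bigr)^{1/2}
\end{equation}
for every polynomial $f$ with $\EE_>f=0$.

The fields $\bv_q=e_q\,q^\perp/|q|$, $q\ne0$, are orthonormal and divergence free. Put
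\[
\sigma(q,k)=\frac{q^\perp\cdot k}{|q|},\qquad \beta(q,k)=\frac{i}{2\pi}\,\frac{\sigma(q,k)}{|k-q|}.
\]
Since $\sigma(q,k)=\sigma(q,k-q)$, we have $|\sigma(q,k)|\le\min\{|k|,|k-q|\}$ and
\begin{equation}\label{vertex}
\int_\Ome h\,\bv_q\cdot\nab\vphi_>\,dx=\sum_{k:\,k-q\in S}\beta(q,k)\,\xi_{k-q}\,\hat h_k .
\end{equation}
In particular $\int_\Ome h_>\bv_q\cdot\nab\vphi_>\,dx=X_qG$, where $X_q=T_q+A_q$ and
\begin{equation}\label{TA}
T_q=\sum_{p,\,p-q\in S}|p|\beta(q,p)\,a_{p-q}^*a_p,\qquad
A_q=\sum_{\substack{p,p'\in S\\ p+p'=q}}\omega(p,p')\,a_pa_{p'} .
\end{equation}
Here we have symmetrized in $(p,p')$, using $\sigma(q,p')=-\sigma(q,p)$, so that
\[
\omega(p,p')=\frac{i}{4\pi}\,\sigma(q,p)\,\frac{|p|^2-|p'|^2}{|p||p'|}.
\]
Because $\bigl||p|^2-|p'|^2\bigr|\le2|q|\max\{|p|,|p'|\}$, the coefficients satisfy
\begin{equation}\label{coef}
|\beta(q,p)|\le1,\qquad|\omega(p,p')|\le|q| .
\end{equation}
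The factor $|q|$ in the second bound reflects the fact that the capillary force is the divergence of a stress.

Set $M_j=2^{-j}N$. A nonempty configuration has \emph{level} $j\ge0$ if the largest modulus of its particles lies in $(M_{j+1},M_j]$. Thus small levels correspond to high frequencies. Let $\Psf_j$ project onto the configurations of level $j$. On these, $K\ge M_j^4/16$.

\begin{definition}\label{def3.1}
A configuration $s$ with largest modulus $M$ is \emph{admissible} if
\[
M\ge\tfrac12N^\delta\qquad\mbox{and}\qquad\sum_{p\in s}|p|^{1/2}\le8M^{1/2}.
\]
A linear combination of admissible configurations is also called admissible.

A \emph{flux} is a family $J=(J_q)$, indexed by $N^\delta\le|q|\le N/2$, in which each $J_q$ is a linear combination of configurations $\{r\}\cup s'$ such that
\[
|r+q|\le\frac{|q|}{64},\qquad |p|\le\frac{|q|}{64}\quad\forall p\in s',\qquad\sum_{p\in s'}|p|^{1/2}\le|q|^{1/2}.
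\]
We call $r$ the \emph{leading particle}. The flux is \emph{internal} if $r+q\in S$ in all these configurations.
\end{definition}

We write $\|J\|^2=\sum_q\|J_q\|^2$, and $J^{[j]}$ for the part of $J$ with $M_{j+1}<|q|\le M_j$. The divergence of $J$ is
\[
\Xc J:=\sum_qX_q^*J_q=\Xc_0J+\Xc_1J .
\]
Here $\Xc_0J$ collects the terms of $\sum_qT_q^*J_q$ in which the leading particle $r$ is replaced by $r+q$, and $\Xc_1J$ collects all other terms.

\subsection{Construction of the fluxes}\label{sec-3.2}
We shall cancel a given error with $\Xc_0J$. This creates the new error $\Xc_1J$, which is smaller in a suitable norm and is cancelled in turn. Let $\Lambda\in(0,1]$, let $R\ge2$ be an integer, and define
\begin{equation}\label{weights}
\Lambda_j=\min\bigl\{2^{j/(R+7)}\Lambda,\ R\bigr\},\qquad
\|f\|_*^2=\sum_j\frac{\|\Psf_jf\|^2}{\Lambda_jM_j^4}.
\end{equation}
The number $\Lambda$ will be a fraction of $\lambda_N/\gamma_N$, and $\Lambda_j$ plays the role of a lower bound for the mobility at level $j$. We first estimate the new error.

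\begin{lemma}\label{lem3.1}
For every flux $J$, the function $\Xc_1J$ is admissible, $\Xc_1J^{[j]}$ has only levels $l\le j+1$, and
\[
\|\Xc_1J\|_*^2\le C\sum_j\frac{\|J^{[j]}\|^2}{\Lambda_j}.
\]
\end{lemma}

\begin{proof}
A configuration occurring in $\Xc_1J$ keeps the leading particle $r$ of a configuration $\{r\}\cup s'$ of some $J_q$. It arises either by moving a particle $p\in s'$ to $p+q$ or by adding two particles. Its largest modulus $M$ is at least $|r|\ge\frac{63}{64}|q|$, and its sum of square roots is at most $|q|^{1/2}+3M^{1/2}\le8M^{1/2}$. This proves the first two assertions.

The function $\Xc_0J^{[j]}$ has only levels at least $j+6$. So if $\psi$ is admissible of level $l\le j+1$, then
\[
\langle\psi,\Xc_1J^{[j]}\rangle=\sum_q\langle T_q\psi,J_q\rangle+\sum_q\langle A_q\psi,J_q\rangle,
\]
where $q$ ranges over $M_{j+1}<|q|\le M_j$. Definition \ref{def3.1} gives
\begin{gather*}
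\sum_p|p|^2\|a_p\psi\|^2\le8M_l^2\|\psi\|^2,\qquad
\sum_{p,p'}(|p||p'|)^{1/2}\|a_pa_{p'}\psi\|^2\le64M_l\|\psi\|^2,\\
\sum_r|r|^{1/2}\|a_rJ_q\|^2\le3M_j^{1/2}\|J_q\|^2 .
\end{gather*}
By \eqref{coef} and the Schwarz inequality,
\begin{align*}
\Bigl|\sum_q\langle T_q\psi,J_q\rangle\Bigr|
&\le\sum_{q,p}|p|\,\|a_p\psi\|\,\|a_{p-q}J_q\|\\
&\le\Bigl(\sum_{q,r}|r|^{1/2}\|a_rJ_q\|^2\Bigr)^{1/2}
\Bigl(\sum_p|p|^2\|a_p\psi\|^2\sum_{0<|r|\le2M_j}|r|^{-1/2}\Bigr)^{1/2}\\
&\le CM_jM_l\|J^{[j]}\|\,\|\psi\| .
\end{align*}
The sum of $(|p||q-p|)^{-1/2}$ over $0<|p|,|q-p|\le M_l$ is at most $CM_l$. Therefore
\[
\Bigl|\sum_q\langle A_q\psi,J_q\rangle\Bigr|
\le M_j\sum_q\|J_q\|\sum_{p+p'=q}\|a_pa_{p'}\psi\|
\le CM_jM_l\|J^{[j]}\|\,\|\psi\| .
\]
Taking $\psi=\Psf_l\Xc_1J^{[j]}$ gives $\|\Psf_l\Xc_1J^{[j]}\|\le CM_jM_l\|J^{[j]}\|$. The sequence $\Lambda_j$ is nondecreasing and $\Lambda_{j+1}\le2\Lambda_j$, so
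\[
\frac{\|\Psf_l\Xc_1J\|}{\Lambda_l^{1/2}M_l^2}\le C\sum_{j\ge l-1}2^{-(j-l)/2}\,\frac{\|J^{[j]}\|}{\Lambda_j^{1/2}} .
\]
Young's inequality for convolutions completes the proof.
\end{proof}

Next we construct a right inverse of $\Xc_0$. Spreading the flux over $R$ dyadic shells gains a factor $1/R$.

\begin{lemma}\label{lem3.2}
Let $f$ be admissible with only levels $i\ge R+7$. There is an internal flux $\Lc f$ with $\Xc_0\Lc f=f$ such that
\begin{equation}\label{lift}
\|\Lc f\|^2\le C\|f\|_*^2,\qquad\|\Xc_1\Lc f\|_*^2\le\frac CR\|f\|_*^2 .
\end{equation}
The largest level occurring in $\Xc_1\Lc f$ is smaller than the largest level occurring in $f$.
\end{lemma}

\begin{proof}
Suppose first that $f$ has a single level $i$. Let $Q_i=\{q:M_{i-6}<|q|\le M_{i-6-R}\}$. Let $\Xi$ be the diagonal operator whose value on a configuration $s$ is
\[
\Xi(s)=\sum_{p\in s}\sum_{q\in Q_i}|p|^2|\beta(q,p)|^2 .
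\]
For every set $Q$ that is invariant under $q\mapsto q^\perp$ we have
\begin{equation}\label{iso}
\sum_{q\in Q}\frac{\sigma(q,p)^2}{|q|^2}=\frac{|p|^2}2\sum_{q\in Q}\frac1{|q|^2}.
\end{equation}
Applying this to the largest particle of $s$ gives $\Xi(s)\ge cRM_i^4$.

Define $(\Lc f)_q=T_q\Xi^{-1}f$ for $q\in Q_i$, and $(\Lc f)_q=0$ otherwise. For $q\in Q_i$ we have $N^\delta\le64M_i<|q|\le N/2$. The operator $T_q$ replaces a particle $p$ of $s$ by $r=p-q$, which belongs to $S$ and is not occupied in $s$. Hence $\Lc f$ is an internal flux with leading particle $r$. Moving $r$ back to $p$ gives
\[
\Xc_0\Lc f=\sum_{q\in Q_i}\sum_p|p|^2|\beta(q,p)|^2a_p^*a_p\,\Xi^{-1}f=f .
\]
For fixed $q$, the new configuration determines its leading particle, and hence determines $p$ and $s$. Different pairs $(s,p)$ thus give orthogonal vectors, and
\begin{equation}\label{lift2}
\|\Lc f\|^2=\langle f,\Xi^{-1}f\rangle\le\frac{C\|f\|^2}{RM_i^4}.
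\end{equation}

In general, set $\Lc f=\sum_i\Lc\Psf_if$. For each $q$ the summands are orthogonal, for the same reason. The first bound in \eqref{lift} follows from \eqref{lift2} and $\Lambda_i\le R$. The set $Q_i$ consists of the shells $i-6-R\le j\le i-7$, on which $\Lambda_j\ge\Lambda_i/2$. By Lemma \ref{lem3.1} and \eqref{lift2},
\[
\|\Xc_1\Lc f\|_*^2\le C\sum_i\frac{\|\Lc\Psf_if\|^2}{\Lambda_i}\le\frac CR\|f\|_*^2 .
\]
By the same lemma, $\Xc_1\Lc\Psf_if$ has only levels at most $i-6$.
\end{proof}

Iteration now moves any admissible error to the highest frequencies.

\begin{lemma}\label{lem3.3}
There is an absolute constant $R_0$ with the following property. If $R\ge R_0$ and $f$ is admissible, then there is an internal flux $J'$ such that $f+\Xc J'$ is admissible and
\[
\|J'\|+\Lambda^{-1/2}\|K^{-1/2}(f+\Xc J')\|\le C\|f\|_* .
\]
The constant $C$ does not depend on $R$ or $\Lambda$.
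\end{lemma}

\begin{proof}
Let $f_0=f$. Given $f_m$, write $f_m=f_m'+f_m''$, where $f_m'$ has levels at least $R+7$ and $f_m''$ has levels less than $R+7$. Set
\[
J_{(m)}=-\Lc f_m',\qquad f_{m+1}=\Xc_1J_{(m)} .
\]
Then $f_{m+1}$ is admissible and $f_m+\Xc J_{(m)}=f_m''+f_{m+1}$. The largest level decreases at each step, so $f_m=0$ for large $m$. Hence $J'=\sum_mJ_{(m)}$ is an internal flux and $f+\Xc J'=\sum_mf_m''$.

If $R_0$ is large, \eqref{lift} gives $\|f_m\|_*\le2^{-m}\|f\|_*$ and $\|J_{(m)}\|\le C\|f_m\|_*$. For $l<R+7$ we have $\Lambda_l\le2\Lambda$, and therefore $\Lambda^{-1}\|K^{-1/2}f_m''\|^2\le32\|f_m\|_*^2$. Summing over $m$ proves the lemma.
\end{proof}

\subsection{The lower bound for the dissipation}\label{sec-3.3}
We can now prove the central estimate of the paper.

\begin{theorem}\label{thm3.1}
Assume \eqref{hyp} and let $\vep\in(0,1)$. There is $\delta\in(0,1)$ such that the following holds for all large $N$, with $n=\lfloor N^{\delta/10}\rfloor$. If $G\in C_c^\infty(V_N)$, $\oG=\EE_>G$, and $\vphi_<\in V_n$ satisfies $\Lt{\nab\vphi_<}\le n^2$, then
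\begin{equation}\label{main-ineq}
\EE_>\Gamma_N(G)\ge(1-\vep)\,\kappa_N\Lt{\nab D\oG(\vphi_<)}^2 .
\end{equation}
\end{theorem}

\begin{proof}
The proof has four steps. We write $h=DG$ and $g=D\oG=\EE_>h_<$. All terms $o(1)$ refer to $N\to\infty$ with $\vep,\delta,R$ fixed, and are uniform in $G$ and $\vphi_<$.

{\em Step 1: Reduction.} Jensen's inequality gives $\EE_>\Lt{\nab h}^2\ge\Lt{\nab g}^2$, which settles the case $\gamma_N=0$. Otherwise let $\Lambda=\min\{1,\vep\lambda_N/\gamma_N\}$. By \eqref{hyp}, $\log(1/\Lambda)=o(\log N)$. Put
\[
y_q=\int_\Ome h\,\bv_q\cdot\nab(\vphi_<+\vphi_>)\,dx,\qquad
\mathcal{A}=\Lambda\,\EE_>\Lt{\nab h}^2+\sum_{q\ne0}\|y_q\|^2 .
\]
By Bessel's inequality, $\EE_>\Gamma_N(G)\ge(1-\vep)\lambda_N\Lt{\nab g}^2+\gamma_N\mathcal{A}$. It therefore suffices to prove
\begin{equation}\label{goal}
\mathcal{A}\ge(1-\vep)\frac{\log N}{4\pi}\Lt{\nab g}^2 .
\end{equation}

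{\em Step 2: Choice of the flux.} Fix $R\ge R_0$ and let $j_1=\lceil(R+7)\log_2(R/\Lambda)\rceil$. Then $1\le j_1=o(\log N)$, and $\Lambda_j=R$ for $j\ge j_1$. Let $Q=\{q:N^\delta\le|q|\le M_{j_1}\}$ and define
\[
J^0_q=\sum_{0<|k|\le n}\beta(q,k)\,\hat g_k\,\xi_{k-q}\quad(q\in Q),\qquad J^0_q=0\quad(q\notin Q).
\]
This is a flux whose configurations are single particles $r=k-q$. We have $|k-q|=(1+o(1))|q|$ on $Q$, and $\sum_{q\in Q}|q|^{-2}=2\pi(1-\delta+o(1))\log N$. So \eqref{iso} yields
\begin{equation}\label{J0}
\|J^0\|^2=\sum_{k}\sum_{q\in Q}|\beta(q,k)|^2|\hat g_k|^2=(1-\delta+o(1))\frac{\log N}{4\pi}\Lt{\nab g}^2 .
\end{equation}
Since $r+q=k\notin S$, we have $\Xc_0J^0=0$. By Lemma \ref{lem3.1}, $f=\Xc J^0$ is admissible and $\|f\|_*\le CR^{-1/2}\|J^0\|$. Let $J'$ be given by Lemma \ref{lem3.3} and set $J=J^0+J'$. Then
\begin{equation}\label{Jbounds}
\|J\|\le(1+CR^{-1/2})\|J^0\|,\qquad \Lambda^{-1/2}\|K^{-1/2}\Xc J\|\le CR^{-1/2}\|J^0\| .
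\end{equation}

{\em Step 3: Interaction with the long waves.} For $|q|\ge N^\delta$ the product $h_<\nab\vphi_<$ does not contribute to $y_q$. Hence
\begin{equation}\label{pairing}
\sum_q\langle J_q,y_q\rangle=\langle\Xc J,G\rangle+I_1+I_2,
\end{equation}
where
\[
I_1=\sum_q\Bigl\langle J_q,\int_\Ome h_>\bv_q\cdot\nab\vphi_<\,dx\Bigr\rangle,\qquad
I_2=\sum_q\Bigl\langle J_q,\int_\Ome h_<\bv_q\cdot\nab\vphi_>\,dx\Bigr\rangle .
\]
Only frequencies of $h$ of modulus at least $N^\delta/2$ enter $I_1$. Also $\|\nab\vphi_<\|_{L^\infty}\le Cn\Lt{\nab\vphi_<}\le Cn^3$. By Bessel's inequality,
\begin{equation}\label{I1}
|I_1|\le Cn^3N^{-\delta}\|J\|\bigl(\EE_>\Lt{\nab h}^2\bigr)^{1/2}.
\end{equation}

By \eqref{vertex}, $I_2=\sum_{0<|k|\le n}\langle Z_k^-+Z_k^+,\hat h_k\rangle$, where
\[
Z_k^-=\sum_q\overline{\beta(q,k)}\,a_{k-q}J_q,\qquad Z_k^+=\sum_q\overline{\beta(q,k)}\,a_{q-k}^*J_q .
\]
The operator $a_{k-q}$ can remove only a leading particle $r$ with $r+q=k\notin S$. As $J'$ is internal, $a_{k-q}J_q'=0$. Thus $Z_k^-$ is the constant $\sum_{q\in Q}|\beta(q,k)|^2\hat g_k$. Since $\EE_>\hat h_k=\hat g_k$, we obtain
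\[
\sum_k\langle Z_k^-,\hat h_k\rangle=\|J^0\|^2 .
\]
In each configuration of $a_{q-k}^*J_q$, the particle $q-k$ is one of the two largest. For fixed $k$, a given configuration therefore comes from at most two values of $q$. Moreover $\|a_{q-k}^*J_q\|^2\le2\|J_q\|^2$, because $q-k$ is occupied at most once in $J_q$. Since $|\beta(q,k)|\le C|k|N^{-\delta}$, it follows that $\|Z_k^+\|\le C|k|N^{-\delta}\|J\|$. Summing over the $O(n^2)$ values of $k$ gives
\begin{equation}\label{I2}
\bigl|I_2-\|J^0\|^2\bigr|\le CnN^{-\delta}\|J\|\bigl(\EE_>\Lt{\nab h}^2\bigr)^{1/2}.
\end{equation}

{\em Step 4: Conclusion.} We insert \eqref{I1} and \eqref{I2} into \eqref{pairing} and use \eqref{dualK}. This gives
\[
\|J^0\|^2\le\Bigl(\|J\|+\Lambda^{-1/2}\|K^{-1/2}\Xc J\|+Cn^3N^{-\delta}\Lambda^{-1/2}\|J\|\Bigr)\mathcal{A}^{1/2}.
\]
We have $n^3N^{-\delta}\Lambda^{-1/2}\le N^{-7\delta/10+o(1)}$. Hence, by \eqref{Jbounds},
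\[
\|J^0\|\le\bigl(1+CR^{-1/2}+o(1)\bigr)\mathcal{A}^{1/2}.
\]
Together with \eqref{J0}, this proves \eqref{goal} if $R$ is large and $\delta$ is small in terms of $\vep$.
\end{proof}

\section{Convergence analysis}\label{sec-4}
We now pass to the limit in the Dirichlet forms and then in the processes. Condition \eqref{hyp} is assumed throughout. We begin with the upper bound.

\begin{lemma}\label{lem4.1}
For every $G\in\Cc$, $\Ec_N(G)\to\Ec(G)$.
\end{lemma}

\begin{proof}
Let $G$ be defined on $V_m$. For fixed $h\in V_m$ put $\mathcal{Q}_N(h)=\Lt{\PP(\Pi_N\vphi\,\nab h)}^2$. A Fourier expansion gives
\[
\int\mathcal{Q}_N(h)\,d\nu=\frac1{4\pi^2}\sum_k|\hat h_k|^2\sum_{\substack{q\ne0\\0<|q-k|\le N}}\frac{\sigma(q,k)^2}{|q-k|^2}+O(1)
=\frac{\log N}{4\pi}\Lt{\nab h}^2+O(1).
\]
The matrix of $\mathcal{Q}_N(h)$, as a nonnegative quadratic form in $(\xi_k)$, is bounded above by $C(h)\operatorname{diag}(|k|^{-2})$. Its variance is therefore at most $C(h)\sum_k|k|^{-4}$. By polarization and \eqref{hyper}, the coefficients of the quadratic form $h\mapsto4\pi\mathcal{Q}_N(h)/\log N$ on $V_m$ converge in every $L^r(\nu)$ to those of $\Lt{\nab h}^2$. Hence both
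\[
\int\Lt{\nab DG}^2w_N\,d\nu\qquad\mbox{and}\qquad\frac{4\pi}{\log N}\int\mathcal{Q}_N(DG)\,w_N\,d\nu
\]
tend to $\Ec(G)$. By \eqref{kappa} and \eqref{Gamma}, $\Ec_N(G)$ is a convex combination of these two numbers.
\end{proof}

For the lower bound we use that the density $w_N$ hardly depends on the short waves.

\begin{lemma}\label{lem4.2}
Let $F_N$ be uniformly bounded functions on $V_N$, and suppose that $F_N\to F$ weakly$\star$ in $L^\infty(\nu)$. Then $\Ec(F)\le\liminf_N\Ec_N(F_N)$.
\end{lemma}

\begin{proof}
We may assume that $\Ec_N(F_N)$ has a finite limit. By approximation and smooth truncation, we may also assume that $F_N\in C_c^\infty(V_N)$. Fix $\vep\in(0,1)$ and take $\delta$ and $n$ from Theorem \ref{thm3.1}.

{\em Step 1: Averaging over the short waves.} Define
\[
G_N=F_N\;\vartheta\bigl(n^{1/4}(U_N-U_n)\bigr)\;\vartheta\bigl(n^{-4}\Lt{\nab\Pi_n\vphi}^2\bigr).
\]
By \eqref{nelson}, Lemma \ref{lem2.1} applies to both cutoffs. Since $n$ is a power of $N$, their energies tend to zero and they tend to $1$ in probability. As $F_N$ is bounded, the product rule gives $\Ec_N(G_N)^{1/2}\le\Ec_N(F_N)^{1/2}+o(1)$, and $G_N\to F$ weakly$\star$.

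On the support of $G_N$ we have $w_N\ge(1-o(1))w_n$ and $\Lt{\nab\vphi_<}\le n^2$. The weight $w_n$ depends only on $\vphi_<$. We may therefore multiply \eqref{main-ineq} by $w_n$ and integrate over $\vphi_<$. With $\oG_N=\EE_>G_N\in C_c^\infty(V_n)$, we get
\begin{equation}\label{step1}
(1-\vep)\int\Lt{\nab D\oG_N}^2w_n\,d\nu\le\Ec_N(F_N)+o(1).
\end{equation}
The functions $\oG_N$ are uniformly bounded. Testing against $\Cc$ shows that $\oG_N\to F$ weakly$\star$.

{\em Step 2: Replacing $w_n$ by $w$.} Let $n_j=2^jn$ and define
\[
\chi_j=\vartheta\bigl(n_j^{1/4}(U_{n_{j+1}}-U_{n_j})\bigr),\qquad\chi=\prod_{j\ge0}\chi_j .
\]
By Lemma \ref{lem2.1}, $\sum_j\Ec(\chi_j)^{1/2}=o(1)$ and $\nu(\chi\ne1)=o(1)$. By \eqref{nelson}, $U_{n_j}\to U$ almost surely. So where $\chi\ne0$ we have $|U-U_n|\le Cn^{-1/4}$, and hence $w\le(1+o(1))w_n$.

The functions $\oG_N\chi_0\cdots\chi_m$ belong to $\Cc$. We apply the product rule to them and let $m\to\infty$. Since $\Ec$ is closed,
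\[
\Ec(\oG_N\chi)^{1/2}\le\Bigl(\int\chi^2\Lt{\nab D\oG_N}^2w\,d\nu\Bigr)^{1/2}+C\sum_j\Ec(\chi_j)^{1/2}.
\]
Combining this with \eqref{step1} gives $(1-\vep)\Ec(\oG_N\chi)\le\Ec_N(F_N)+o(1)$. Finally, $\oG_N\chi\to F$ weakly in $L^2(\rho)$, and a closed form is weakly lower semicontinuous. Letting $N\to\infty$ and then $\vep\to0$ completes the proof.
\end{proof}

We say that functions $g_N$ on $V_N$ converge \emph{boundedly} to $g$ if they are uniformly bounded and $g_N\to g$ in $\nu$-probability. Since $w_N\to w>0$ in $L^1(\nu)$, for uniformly bounded sequences this is equivalent to $\int|g_N-g|^2w_N\,d\nu\to0$, and also to convergence in $L^2(\rho)$. Our main result is the following.

\begin{theorem}\label{thm4.1}
Let $\lambda_N>0$ and $\gamma_N\ge0$ satisfy \eqref{hyp}, and let $\kappa_N$ be given by \eqref{kappa}. Let $\vphi^N$ solve \eqref{galerkin} with initial law $f_N\rho_N$, where the probability densities $f_N$ converge boundedly to $f$. Then, for all $s,T>0$, the process $\Phi^N(t)=\vphi^N(t/\kappa_N)$ converges in law in $C([0,T];H^{-s}(\Ome))$ to the Markov process $\Phi$ with initial law $f\rho$ and semigroup $P_t$, that is, to the stochastic Cahn--Hilliard dynamics \eqref{sch}. Moreover, $P_t^Ng_N\to P_tg$ boundedly whenever $g_N\to g$ boundedly.
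\end{theorem}

\begin{proof}
We argue in three steps.

{\em Step 1: Resolvents.} Let $g_N\to g$ boundedly and $F_N=(1-L_N)^{-1}g_N$. By the Markov property, the $F_N$ are uniformly bounded. They minimize
\[
\Psi_N(F)=\Ec_N(F)+\int(F^2-2g_NF)\,d\rho_N .
\]
Define $\Psi$ in the same way from $\Ec$, $g$ and $\rho$. Let $F$ be the weak$\star$ limit of a subsequence of $F_N$. Along this subsequence, Lemmas \ref{lem4.2} and \ref{lem4.1} give
\[
\Psi(F)\le\liminf\Psi_N(F_N)\le\limsup\Psi_N(F_N)\le\inf_{G\in\Cc}\Psi(G)=\min\Psi .
\]
Hence $F=(1-L)^{-1}g$ and $\Psi_N(F_N)\to\Psi(F)$. The energy and the $L^2$ term are each lower semicontinuous, and the linear term converges. It follows that $\int F_N^2\,d\rho\to\int F^2\,d\rho$, so $F_N\to F$ in $L^2(\rho)$. The limit does not depend on the subsequence, and thus $F_N\to(1-L)^{-1}g$ boundedly.

{\em Step 2: Finite-dimensional distributions.} By iteration, Step 1 applies to every polynomial in the resolvent. For $t>0$, the function $e^{-tx}$ is a uniform limit on $[0,\infty)$ of polynomials in $(1+x)^{-1}$. The spectral theorem and the bound $|P_t^Ng_N|\le\sup|g_N|$ now show that $P_t^Ng_N\to P_tg$ boundedly. Products preserve bounded convergence. So for $G_1,\dots,G_m\in\Cc$ and $0\le t_1<\dots<t_m$,
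\[
\EE\prod_{i=1}^mG_i(\Phi^N(t_i))\longrightarrow\int f\,P_{t_1}\bigl(G_1P_{t_2-t_1}(G_2\cdots P_{t_m-t_{m-1}}G_m)\bigr)\,d\rho .
\]

{\em Step 3: Tightness.} Since the $f_N$ are uniformly bounded, it suffices to treat the stationary processes. Let $\ell$ be the real or imaginary part of $\xi_k$, $|k|\le N$. Then
\[
\Gamma_N(\ell)\le C|k|^4\bigl(\lambda_N+\gamma_N\Lt{\Pi_N\vphi}^2\bigr).
\]
By \eqref{nelson} and \eqref{hyper}, the $L^r(\rho_N)$ norm of $\kappa_N^{-1}\Gamma_N(\ell)$ is at most $C(r)|k|^4$, and that of $\ell$ is at most $C(r)$. The Lyons--Zheng decomposition \cite[Theorem 5.7.1]{fot} writes an increment of $\ell(\Phi^N)$ as half the difference of a forward and a backward martingale increment. Both martingales have quadratic variation density $2\kappa_N^{-1}\Gamma_N(\ell)$. The Burkholder--Davis--Gundy inequality therefore gives
\[
\bigl(\EE|\ell(\Phi^N(t))-\ell(\Phi^N(t'))|^r\bigr)^{1/r}\le C(r)\min\{1,|k|^2|t-t'|^{1/2}\}\le C(r)\bigl(|k|^4|t-t'|\bigr)^\theta
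\]
for $r\ge2$ and $0<\theta\le\frac12$. Choose $\theta=\min\{s/16,1/2\}$, so that $\sum_k|k|^{-2-s+8\theta}<\infty$. By Minkowski's inequality,
\[
\EE\|\Phi^N(t)-\Phi^N(t')\|_{H^{-s/2}}^r\le C|t-t'|^{\theta r},\qquad\EE\|\Phi^N(0)\|_{H^{-s/2}}^r\le C .
\]
For $r>1/\theta$, Kolmogorov's criterion and the compact embedding $H^{-s/2}\subset H^{-s}$ give tightness in $C([0,T];H^{-s})$. Step 2 identifies every limit point.
\end{proof}

The theorem describes what happens on the original time scale as well.

\begin{corollary}\label{cor4.1}
Let $\vphi^N$ be the stationary solution of \eqref{galerkin}.
\begin{enumerate}
\item[\rm(i)] If $\lambda,\gamma>0$ are fixed and $t\ne t'$, then $(\vphi^N(t),\vphi^N(t'))$ converges in law to $\rho\otimes\rho$. In particular, there is no limit that is continuous in time.
\item[\rm(ii)] If \eqref{hyp} holds, $\lambda_N\to\lambda_*$ and $\gamma_N\log N\to4\pi\gamma_*$, with $0<\lambda_*+\gamma_*<\infty$, then $\vphi^N$ converges in law to $\Phi((\lambda_*+\gamma_*)\,\cdot\,)$. The value $\lambda_*=0$ is allowed.
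\item[\rm(iii)] If $W=0$ and $\lambda,\gamma>0$ are fixed, then for each $k\ne0$ and $t\ge0$,
\[
\EE\Bigl[\xi_k\Bigl(\vphi^N\Bigl(\frac{4\pi t}{\gamma\log N}\Bigr)\Bigr)\,\overline{\xi_k(\vphi^N(0))}\Bigr]\longrightarrow e^{-|k|^4t}.
\]
\end{enumerate}
\end{corollary}

\begin{proof}
For (i), let $G\in\Cc$ and $T>0$. Since $\kappa_N|t-t'|\ge T$ for large $N$, Theorem \ref{thm4.1} gives
\[
\limsup_N\Bigl\|P^N_{\kappa_N|t-t'|}G-\int G\,d\rho_N\Bigr\|_{L^2(\rho_N)}\le\Bigl\|P_TG-\int G\,d\rho\Bigr\|_{L^2(\rho)} .
\]
By Lemma \ref{lem2.2}, the right-hand side tends to zero as $T\to\infty$. This proves asymptotic independence, and the marginals converge to $\rho$.

Part (ii) follows from $\kappa_N\to\lambda_*+\gamma_*$. In (iii), $4\pi\kappa_N/(\gamma\log N)\to1$, and $\xi_k(\Phi)$ is an Ornstein--Uhlenbeck process with rate $|k|^4$. The moments converge because $\xi_k(\vphi^N(t))$ is a standard Gaussian at every time.
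\end{proof}

\begin{remark}\label{rem4.1}
For $W=0$, the dilation $(x,t)\mapsto(Nx,N^4t)$ turns \eqref{galerkin} into the same system, with the same $\lambda$ and $\gamma$, on a torus of side $2\pi N$ with cutoff $1$. Part (iii) then says that a wave with wavenumber $|k|$ of order $1/N$ relaxes exponentially, at the asymptotic rate $\frac{\gamma}{4\pi}|k|^4\log\frac1{|k|}$. This replaces the rate $\lambda|k|^4$ of the model without flow and does not depend on $\lambda$.
\end{remark}

We close by noting what is not covered. Our argument uses the bare mobility to absorb errors at the highest frequencies, and we do not know whether \eqref{kappa} remains correct when $\lambda_N/\gamma_N$ is a negative power of $N$ or is zero. Initial laws that are singular with respect to equilibrium are not treated. Finally, for $W\ne0$ the torus is fixed, so the results make no claim about the infinite volume dynamics at an Ising critical point.

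\end{document}
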